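\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\cpl}{\mathrm{cpl}}
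\newcommand{\mcpl}{\mathrm{mcpl}}
\newcommand{\height}{\mathrm{ht}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[A short proof of effective equidistribution]
{A short proof of effective equidistribution for semisimple adelic periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the effective equidistribution theorem of Einsiedler,
Lindenstrauss, Mohammadi and Wieser for semisimple adelic periods in compact
quotients. A Hecke operator at one prime yields almost invariance, at all other
primes, under a family of rational conjugates of the acting group. The Lie
algebras of these conjugates span the ambient Lie algebra, and we conclude at a
second prime modulo which they still span. Unipotent shearing, effective
generation of subgroups and effective linearization are not needed.
\end{abstract}

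\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Many questions about integral points ask, in another language, how a closed orbit
of a subgroup is spread out in an arithmetic quotient. Linnik's work on ternary
quadratic forms \cite{Linnik} is the classical example. For subgroups generated
by unipotent elements, Mozes and Shah \cite{MS} described the possible limits of
such orbits, building on Ratner's measure classification \cite{Ratner} and on the
linearization technique of Dani and Margulis \cite{DM}. Gorodnik and Oh \cite{GO}
obtained an adelic version under a splitting condition at a fixed place.
Ellenberg and Venkatesh \cite{EV} used $p$-adic measure classification to prove a
local-global principle for representations of quadratic forms.

Polynomial error terms for semisimple groups go back to Einsiedler, Margulis and
Venkatesh \cite{EMV}, who treated real orbits with finite centralizer. Together
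with Mohammadi \cite{EMMV} they handled adelic periods of maximal subgroups, with
no splitting condition. Wieser \cite{Wieser} allowed centralizers in the real
case. The general theorem for compact adelic quotients is due to Einsiedler,
Lindenstrauss, Mohammadi and Wieser \cite{ELMW}.

In all of these effective proofs, two nearby generic points are sheared apart to
produce one new direction of almost invariance. The directions found must then be
assembled into a group. In \cite{ELMW} this takes an effective form of
Greenberg's theorem, the avoidance principle of \cite{LMMS}, the diameter bound
of \cite{MSGT}, a closing lemma for approximate normalizers, an alignment lemma,
and an induction over perturbed $p$-adic subgroups. Here we reprove the theorem
of \cite{ELMW} without these tools, by obtaining all directions at once.

\subsection{Equidistribution of adelic periods}
Let $F$ be a number field with adele ring $\A$, and let $D_F$ be the absolute
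value of its discriminant. Square brackets denote images in
$\SL_N(F)\backslash\SL_N(\A)$. For a connected semisimple $F$-subgroup
$\bM<\SL_N$, let $\widetilde\bM$ be its simply connected cover and let
$\bM(\A)^+$ be the image of $\widetilde\bM(\A)$. Fix $g\in\SL_N(\A)$. The
\emph{period}
\[
Y_\bM=[\bM(\A)^+g]
\]
is an orbit of $g^{-1}\bM(\A)^+g$ and carries an invariant probability measure
$\mu_{Y_\bM}$. If $\xi_\fm$ spans the top exterior power of the Lie algebra
$\fm\subset\Mat_N(F)$ of $\bM$, the \emph{complexity} of the period is
\[
\cpl(Y_\bM)=\prod_v\|g_v^{-1}.\xi_\fm\|_v .
\]
The action is by conjugation, and $\|\cdot\|_v$ is the maximum of the coordinates
in the normalized absolute value of $F_v$. Complexities are bounded below in
terms of $N$ and $[F:\Q]$, by the product formula for the Gram determinant of the
trace form on $\fm$.

Let $\bH\subset\bG\subset\SL_N$ be connected semisimple $F$-groups, and put
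$X=Y_\bG$ and $Y=Y_\bH$. The obstruction to equidistribution of $Y$ in $X$ is
measured by
\[
\mcpl(Y)=\min\{\cpl(Y_\bM):\ \bH\subset\bM\subsetneq\bG,\
\bM\text{ connected semisimple over }F\},
\]
which is $\infty$ if $\bH=\bG$. Write $G=g^{-1}\bG(\A)^+g$. For an integer
$L\geq1$, let $K(L)$ be the group of finite adelic elements of $G$ that are
integral and congruent to $1$ modulo $L$. A function on $X$ has \emph{level $L$}
if it is $K(L)$-invariant; we do not ask that $L$ be minimal. Its norm
$\|f\|_{C^1}$ is the supremum of $|f|$ and of the derivatives along an
orthonormal basis of the archimedean Lie algebra of $G$, for the standard inner
product on $\Mat_N(F\otimes\R)$.

\begin{theorem}\label{thm:main}
There is $A_1\geq1$ such that, if $\bG$ is $F$-anisotropic, every $C^1$-function
$f$ of level $L$ on $X$ satisfies
\[
|\mu_Y(f)-\mu_X(f)|\ll
\frac{\bigl(D_F\,\cpl(X)\bigr)^{A_1}}{\mcpl(Y)^{1/A_1}}\,L\,\|f\|_{C^1}.
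\]
Both $A_1$ and the implied constant depend only on $N$ and $[F:\Q]$.
\end{theorem}

\begin{theorem}\label{thm:intermediate}
There is $A_2\geq1$, depending only on $N$ and $[F:\Q]$, with the following
property. Let $\bG$ be $F$-anisotropic and let
$B\geq A_2D_F^{A_2}\max\{1,\cpl(X)\}^{A_2}$. Then some connected semisimple
$F$-group $\bH\subset\bM\subset\bG$ has $\cpl(Y_\bM)\leq B$ and
\[
|\mu_Y(f)-\mu_{Y_\bM}(f)|\leq B^{-1/A_2}L\,\|f\|_{C^1}
\]
for all $L$ and all $C^1$-functions $f$ of level $L$ on $X$.
\end{theorem}

Taking for $\bG$ and $\bH$ the images of the homomorphisms $\rho$ and $\iota$ of
\cite{ELMW} gives Theorems 1.1 and 1.2 of that paper. There $g$ lies in
$\bG(\A)$; we allow any $g$ so that intermediate periods can serve as ambient
spaces. The results on quadratic forms in \cite[\S2]{ELMW} are deduced from
Theorem~\ref{thm:main}, and we do not repeat that deduction.

\subsection{Ingredients and earlier ideas}
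No statement from \cite{ELMW} is used. We quote two deep theorems, both of which
also underlie that paper: the uniform form of property $(\tau)$
(Theorem~\ref{thm:tau}), and the fact that simply connected groups have Tamagawa
number one. Apart from a result of Vasiu \cite{Vasiu} on integral models, the
remaining tools are textbook material.

Several ideas are borrowed. That generic points differing by a centralizing
element give invariance under that element is familiar from Ratner's work, and an
effective form is an auxiliary step in \cite[\S9]{ELMW}. The use of a spectral
gap, first on $Y$ to find generic points and then on $X$ to conclude, follows
\cite{EMV,EMMV,ELMW}. So does the use of returns to produce rational elements of
small height. Primes of logarithmic size appear in \cite{EMMV}. The two
reductions in \S\ref{sec:proof}, through intermediate periods and by restriction
of scalars, are adapted from \cite[\S10]{ELMW}. In \S\ref{sec:closing} we draw on
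Furstenberg's proof of the Borel density theorem \cite{Furstenberg}, on the
expansion of vectors by random walks \cite{EM}, and on escape from subvarieties
\cite{EMO}.

Two points appear to be new. The prime at which almost invariance is exploited is
chosen \emph{after} the generic points, in the spirit of strong approximation for
Zariski dense subgroups \cite{Weisfeiler}. As a result the closing lemma only has
to deal with exact containment in a rational subspace, and this has a short
proof.

\section{Notation and preliminaries}

\subsection{Setup}\label{sec:setup}
Until \S\ref{sec:numberfield} we take $F=\Q$, and $\bG$ is always anisotropic.
Implied constants depend only on $N$. So do the positive exponents denoted by
$\star$, which may change from one occurrence to the next. We put
\[
d=\dim\bG,\qquad c=2+\cpl(X),\qquad \mu=\mu_Y,\qquad (u.f)(x)=f(xu).
\]
Let $\fh\subset\fg\subset\Mat_N(\Q)$ be the Lie algebras of $\bH$ and $\bG$.
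Subspaces and subalgebras of $\fg$ are always rational. The semisimple
subalgebras are exactly the Lie algebras of connected semisimple $\Q$-subgroups.
By anisotropy, $\fg$ has no nonzero nilpotent element and $\bG(\Q)$ has no
nontrivial unipotent element.

Let $H=g^{-1}\bH(\A)^+g$. This is a subgroup of $G$, because
$\widetilde\bH\to\bG$ lifts to $\widetilde\bG$. The component $G_v$ of $G$ at a
place $v$ has Lie algebra $\fg_v=\Ad(g_v^{-1})(\fg\otimes\Q_v)$. For a prime
$\ell$ we write $\fg_\ell[0]$ and $G_\ell[0]$ for the integral matrices in
$\fg_\ell$ and $G_\ell$, and $G_\ell[1]$ for the elements of $G_\ell[0]$
congruent to $1$ modulo $\ell$. The same notation applies to $H$. If $z\ll1$ is
the degree of $\widetilde\bG\to\bG$, then every $z$-th power in $\bG(\Q_\ell)$
lifts to $\widetilde\bG(\Q_\ell)$, and likewise for $\bH$. Hence, for $\ell$
large in terms of $N$,
\begin{equation}\label{eq:exp}
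G_\ell[1]=\exp(\ell\,\fg_\ell[0]),\qquad H_\ell[1]=\exp(\ell\,\fh_\ell[0]).
\end{equation}

Replacing $g$ by $hg$ with $h\in\bH(\A)^+$ changes none of $G$, $H$, the periods
$Y_\bM$ with $\bM\supset\bH$, or their complexities. We may therefore move the
\emph{base point} $[g]$ to any point of $Y$.

\subsection{Heights}
Consider the lattice and the Euclidean norm
\[
\Lambda=\{x\in\fg:\ \Ad(g_\ell^{-1})x\in\fg_\ell[0]\text{ for all primes }\ell\},
\qquad |x|=\|\Ad(g_\infty^{-1})x\|,
\]
where $\|\cdot\|$ is the Hilbert--Schmidt norm. Then
$[\Lambda,\Lambda]\subset\Lambda$ and $|[x,x']|\leq2|x||x'|$. For a subspace
$V\subset\fg$ let $\height(V)$ be the covolume of $V\cap\Lambda$. If $\xi_V$ is
the wedge of a $\Z$-basis of $V\cap\Lambda$, then $g_\ell^{-1}.\xi_V$ has norm
one for every prime $\ell$. Thus
\begin{equation}\label{eq:height}
\height(V)\asymp\prod_v\|g_v^{-1}.\xi_V\|_v,
\qquad\text{and in particular}\qquad \height(\fm)\asymp\cpl(Y_\bM).
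\end{equation}

A nonzero $x\in\Lambda$ has integral characteristic polynomial and is not
nilpotent. It therefore has an eigenvalue of modulus at least one, so $|x|\geq1$.
By Minkowski's second theorem,
\begin{equation}\label{eq:basis}
V\cap\Lambda\text{ has a $\Z$-basis of vectors of length }\ll\height(V).
\end{equation}
We use such a basis of $\Lambda$ to identify $\Lambda$ with $\Z^d$. The norm
$|\cdot|$ and the coordinate norm then agree up to a factor $\ll c^\star$, and
the structure constants of $\fg$ are integers $\ll c^\star$. By Cramer's rule,
one can pass between integral spanning vectors and integral defining equations of
a subspace at polynomial cost in the coefficients. So a bound for either of
these, or for $\height(V)$, bounds the other two polynomially, up to a factor
$\ll c^\star$.

\begin{lemma}\label{lem:algebra}
If $\fl\subset\fg$ is a subalgebra, then $[\fl,\fl]$ is semisimple. If
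$\fn\subset\fg$ is an ideal, then $\height(\fn)\ll c^\star$.
\end{lemma}

\begin{proof}
The ideal $[\fl,\operatorname{rad}\fl]$ consists of nilpotent matrices, so it
vanishes and $\fl$ is reductive. For the second claim, pull the Killing form of
$\fg/\fn$ back to $\fg$. Its radical is $\fn$, and its value on $x,x'\in\Lambda$
is an integer $\ll|x||x'|$. So $\fn$ is defined by integral equations with
coefficients $\ll c^\star$.
\end{proof}

\subsection{Volume of small neighborhoods}
For $0<\eps\leq\eps_0$ let
\[
\Omega(\eps,L)=\exp\{x\in\fg_\infty:\|x\|<\eps\}\times K(L),
\qquad \Omega=\Omega(\eps_0,1).
\]
We fix $\eps_0=\eps_0(N)$ so small that $\Omega(\eps/3,L)^2\subset\Omega(\eps,L)$
and that every $u\in\Omega^2$ has two properties: $\Ad(u_\infty)$ has operator
norm at most $2$, and each coefficient of the characteristic polynomial of
$u_\infty$ differs from that of $(t-1)^N$ by less than $1$.

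\begin{lemma}\label{lem:volume}
For every $x\in X$ the map $u\mapsto xu$ is injective on $\Omega$, and
\[
\mu_X(x\Omega(\eps,L))\gg(cL/\eps)^{-\star}.
\]
Moreover, $X$ is covered by $\ll(cL/\eps)^\star$ sets of the form
$x\Omega(\eps,L)$.
\end{lemma}

The proof is a computation with the Tamagawa measure; see
Appendix~\ref{app:volume}.

\subsection{Good primes}
Let $\bM$ be $\bG$ or $\bH$. Let $\Delta(\fm)$ be the absolute value of the
discriminant of the Killing form of $\fm$ on $\fm\cap\Lambda$. This is a positive
integer $\ll\height(\fm)^2$. A prime $\ell$ is \emph{good for $\fm$} if it
exceeds a sufficiently large constant depending on $N$ and does not divide
$\Delta(\fm)$. The latter condition depends only on $\fm_\ell[0]$, so it is
independent of the base point. A \emph{good prime} is one that is good for $\fh$.

For large $P$ the primes in $[P,2P]$ have product at least $e^{P/2}$. So there is
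$C=C(N)$ such that, for every integer $J\geq1$,
\begin{equation}\label{eq:primes}
[P,2P]\text{ contains a good prime not dividing $J$ if }
P\geq C\log\bigl(J(2+\cpl(Y))\bigr).
\end{equation}

\begin{lemma}\label{lem:good}
Let $\ell$ be good for $\fm$. Let $j$ be the covering map of $\widetilde\bM$
followed by $x\mapsto g_\ell^{-1}xg_\ell$.
\begin{enumerate}
\item $\widetilde\bM_{\Q_\ell}$ extends to a semisimple group scheme
$\mathcal M$ over $\Z_\ell$ such that $j$ identifies
$\operatorname{Lie}\mathcal M$ with $\fm_\ell[0]$ and
$j(\mathcal M(\Z_\ell))\subset\SL_N(\Z_\ell)$.
\item $\fm_\ell[0]$ contains an $\mathfrak{sl}_2$-triple that lies in no proper
ideal of $\fm_\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[Cor.~1.3]{Vasiu}, if the Lie algebra of an adjoint $\Q_\ell$-group has a
$\Z_\ell$-form with perfect Killing form, then the group extends to an adjoint
group scheme having that form as its Lie algebra. Apply this to $\fm_\ell[0]$ and
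let $\mathcal M$ be the simply connected cover. Since $\ell$ is large, it has the
same Lie algebra.

By Lang's theorem and Hensel's lemma, $\mathcal M$ has a Borel subgroup
containing a maximal torus. This torus splits over the ring of integers $\cO$ of
a finite unramified extension (see \cite{Conrad}). As $\mathcal M$ is simply
connected and $\cO$ is local, $\mathcal M(\cO)$ is generated by root elements.
Their images under $j$ are exponentials of nilpotent matrices in $\Mat_N(\cO)$,
and these are integral because $\ell>N$. This gives (1).

By Hilbert's Theorem 90 we can choose generators $x_\alpha$ of the simple root
spaces over $\cO$ that are permuted by the Galois group. Let $x_{-\alpha}$ be the
opposite generators, normalized so that $[x_\alpha,x_{-\alpha}]$ is the coroot
$h_\alpha$. Write the sum of the positive coroots as $\sum n_\alpha h_\alpha$.
The principal triple
$(\sum x_\alpha,\ \sum n_\alpha h_\alpha,\ \sum n_\alpha x_{-\alpha})$ is
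integral and Galois invariant, and it projects nontrivially to every simple
factor. This gives (2).
\end{proof}

\subsection{Spectral input}
For each good prime $p$, fix a triple $(e^+,e^0,e^-)$ in $\fh_p[0]$ as in
Lemma~\ref{lem:good}. It integrates to a homomorphism
$\theta_p\colon\SL_2(\Q_p)\to H_p$ that factors through $\widetilde\bH$. Put
$a=\operatorname{diag}(p^{-1},p)$. Let $\nu_p$ be the distribution of
$\theta_p(k_1ak_2)$ for independent Haar distributed $k_1,k_2\in\SL_2(\Z_p)$, and
define the Hecke operator
\[
T_pf(x)=\int f(xh)\,d\nu_p(h).
\]
The measure $\nu_p$ is invariant under $h\mapsto h^{-1}$. The group
$\theta_p(\SL_2(\Z_p))$ is generated by $\exp(\Z_pe^\pm)$, so it is integral. The
double coset of $\theta_p(a)$ under this group contains $\exp(e^+/p)$. Therefore
\begin{equation}\label{eq:support}
p^Nh^{\pm1}\in\Mat_N(\Z_p)\qquad\text{for all }h\in\operatorname{supp}\nu_p.
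\end{equation}

\begin{theorem}[Property $(\tau)$; \cite{Clozel,Oh,GMO}, see also
{\cite[\S4]{EMMV}}]\label{thm:tau}
There is an integer $t=t(N)\geq1$ with the following property. Let $\mathbf S$ be
a simply connected semisimple $\Q$-group of dimension less than $N^2$. Let
$\theta\colon\SL_2\to\mathbf S$ be a $\Q_p$-homomorphism that projects
nontrivially to every $\Q_p$-almost simple factor. Then the $t$-th tensor power
of $L^2_0(\mathbf S(\Q)\backslash\mathbf S(\A))$ is a tempered representation of
$\SL_2(\Q_p)$.
\end{theorem}

Here $L^2_0$ denotes the functions of mean zero. To match this with the
literature, note that for $\Q$-almost simple $\mathbf S$, \cite[Thm.~1.11]{GMO}
gives a dense set of vectors whose matrix coefficients at $\theta(a)^n$ are
$O(p^{-\tau n})$, with $\tau=\tau(N)>0$. Taking tensor products extends this to
all $\mathbf S$. The constant in the $O$-term plays no role in temperedness
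\cite[Thm.~1]{CHH}.

By \cite[Thm.~2]{CHH}, two $\SL_2(\Z_p)$-fixed unit vectors in $L^2_0$ then have
matrix coefficient at $a$ bounded by $\Xi(a)^{1/t}\leq(3/p)^{1/t}$, where $\Xi$
is the Harish-Chandra function. Put $\kappa=1/(2t)$. Pulling functions back to
$\widetilde\bH(\Q)\backslash\widetilde\bH(\A)$, we obtain for every good prime
\begin{equation}\label{eq:gapY}
\|T_p\|_{L^2_0(\mu)}\leq p^{-\kappa}.
\end{equation}
Suppose $\fh$ lies in no proper ideal of $\fg$. Then $\fh_p$, and hence the
triple, generates $\fg_p$ as an ideal. In that case we also have
\begin{equation}\label{eq:gapX}
\|T_p\|_{L^2_0(\mu_X)}\leq p^{-\kappa}.
\end{equation}

\section{Outline of the proof}\label{sec:outline}

\subsection{Standing assumptions}\label{sec:standing}
Suppose $\bH\neq\bG$, and put
\[
\Theta=\mcpl(Y),\qquad R=C_0\,c\,\log(2+\cpl(Y)),
\]
where $C_0=C_0(N)$ is large. In \S\S\ref{sec:outline}--\ref{sec:invariance} we
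assume that
\begin{equation}\label{eq:standing}
\Theta\geq R^{A_0}.
\end{equation}
The constant $A_0=A_0(N)$ is chosen after all other exponents in these sections,
so that each of the finitely many small powers of $\Theta$ used there exceeds
$R$. By Lemma~\ref{lem:algebra} and \eqref{eq:standing}, $\fh$ lies in no proper
ideal of $\fg$. In particular $\fh\neq0$, and \eqref{eq:gapX} holds.

\subsection{Strategy}
Each point $y=[gu]$ of $Y$ near the base point determines a rational conjugate
$\fh_y$ of $\fh$. The proof has three steps.
\begin{enumerate}
\item[(A)] Few points $y$ have $\fh_y$ inside any given proper subspace of $\fg$.
\item[(B)] If $[g]$ and $y$ are generic for $T_p$ and $u$ is close to $1$ at the
single place $p$, then $\mu$ is almost invariant under $u$. By (A), the algebras
$\fh_y$ of such points span $\fg$.
\item[(C)] They still span modulo some small good prime $q$. Hence $\mu$ is
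almost invariant under all of $G_q[1]$, and \eqref{eq:gapX} finishes the proof.
\end{enumerate}

\subsection{Rational conjugates}
For $y\in Y\cap[g]\Omega$, let $u_y\in\Omega$ be the unique element with
$y=[gu_y]$. Since $y\in Y$, we can write $gu_y=\gamma hg$ with
$\gamma\in\SL_N(\Q)$ and $h\in\bH(\A)^+$. Then $\gamma\in\bG(\Q)$, and we put
$\fh_y=\Ad(\gamma)\fh$. At every place $v$,
\begin{equation}\label{eq:hy}
\fh_y\otimes\Q_v=\Ad(g_vu_{y,v})\fh_v .
\end{equation}
So $\fh_y$ depends only on $y$, and it does so measurably.

\begin{lemma}\label{lem:conjugates}
We have $\height(\fh_y)\ll\cpl(Y)$. Every semisimple subalgebra
$\fh_y\subset\fm\subsetneq\fg$ has $\height(\fm)\gg\Theta$.
\end{lemma}

\begin{proof}
Let $\fm\supset\fh_y$ be semisimple. Then $\fm'=\Ad(\gamma^{-1})\fm$ contains
$\fh$, so $h$ fixes $\xi_{\fm'}=\gamma^{-1}.\xi_\fm$. Hence
$g^{-1}.\xi_{\fm'}=g^{-1}h^{-1}\gamma^{-1}.\xi_\fm=u_y^{-1}g^{-1}.\xi_\fm$. By
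\eqref{eq:height}, $\height(\fm')\asymp\height(\fm)$, and both claims follow.
\end{proof}

For a subspace $V\subset\fg$ put $E_V=\{y\in Y\cap[g]\Omega:\fh_y\subset V\}$.
Step (A) is the following statement, proved in \S\ref{sec:closing}.

\begin{proposition}\label{prop:closing}
There is $\delta_1=\delta_1(N)>0$ such that $\mu(E_V)\leq\Theta^{-\delta_1}$ for
every choice of base point and every proper subspace $V\subset\fg$.
\end{proposition}

\subsection{Almost invariance}
For $u\in G$ and $Q\geq1$ let
\[
\err_Q(u)=\sup\bigl\{|\mu(u.f)-\mu(f)|:\
f\text{ has level at most }Q,\ \|f\|_{C^1}\leq1\bigr\}.
\]
Steps (B) and (C) give the next statement, proved in \S\ref{sec:invariance}.

\begin{proposition}\label{prop:invariance}
There are $\delta_2=\delta_2(N)>0$ and a good prime $q\leq2R$ such that, for
$Q=\Theta^{\delta_2}$, we have $\err_Q(k)\ll Q^{-1}$ for all $k\in G_q[1]$.
\end{proposition}

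\section{A closing lemma for rational subspaces}\label{sec:closing}

\subsection{Expansion in linear representations}

\begin{lemma}\label{lem:expansion}
Let $W$ be an algebraic representation of $\SL_2$ over $\Q_p$. There is a
seminorm $\|\cdot\|'$ on $W$ with the following property. If $w\in W$ is not
fixed by $\SL_2$, and $k_1,k_2\in\SL_2(\Z_p)$ are Haar distributed, then
\[
\|(k_1ak_2)^{-1}.w\|'\leq\|w\|'
\]
has probability at most $\dim(W)/p$.
\end{lemma}

\begin{proof}
Write $W$ as a direct sum of spaces of binary forms, with
$h^{-1}.\phi=\phi\circ h$. Let $\|w\|'$ be the largest absolute value of a
coefficient in the components of positive degree. This seminorm is
$\SL_2(\Z_p)$-invariant. Scale $w$ so that $\|w\|'=1$, and let $\phi$ be a
component of degree $n\geq1$ that is nonzero modulo $p$. With $e_1=(1,0)^t$,
\[
\|(k_1ak_2)^{-1}.w\|'\geq|\phi(k_1ae_1)|_p=p^n|\phi(k_1e_1)|_p .
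\]
The right side exceeds $1$ unless $k_1e_1$ reduces to one of the at most $n$
zeros of $\phi$ in $\mathbb P^1(\mathbb F_p)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:closing}}
We use induction on $\dim V$. For $V=0$ the set $E_V$ is empty. Suppose
$\mu(E_{V'})\leq\Theta^{-\delta}$ whenever $\dim V'<\dim V$. Let $\alpha>0$ be
small in terms of $\delta$ and $N$. By \eqref{eq:primes} and \eqref{eq:standing}
there is a good prime $p\in[\Theta^\alpha,2\Theta^\alpha]$, and $p\geq R$. Write
$E=E_V$ and consider the set of returns
\[
\cR=\{(y,h)\in Y\times\operatorname{supp}\nu_p:\ y\in E,\ yh\in E\}.
\]
With $\lambda=\mu\times\nu_p$, the bound \eqref{eq:gapY} gives
\begin{equation}\label{eq:returns}
\lambda(\cR)=\langle T_p1_E,1_E\rangle\geq\mu(E)^2-p^{-\kappa}.
\end{equation}

\medskip\noindent\textsc{Step 1: Rational elements.}
For $(y,h)\in\cR$ we have $[gu_yh]=[gu_{yh}]$. Hence
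\[
\gamma=\gamma(y,h):=g\,u_y\,h\,u_{yh}^{-1}\,g^{-1}\in\bG(\Q),
\]
and $\Ad(\gamma)\fh_{yh}=\fh_y$ by \eqref{eq:hy}. By \eqref{eq:support}, the maps
$p^{2N}\Ad(\gamma)^{\pm1}$ send $\Lambda$ into itself. By the choice of $\eps_0$,
the maps $\Ad(\gamma)^{\pm1}$ have norm at most $2$ for $|\cdot|$. So
$p^{2N}\Ad(\gamma)$ is an integer matrix with entries at most $p^\star$, and
$\Ad(\gamma)$ takes at most $p^\star$ values.

Let $\cR_0\subset\cR$ be the set where $\Ad(\gamma)V=V$. If
$(y,h)\in\cR\setminus\cR_0$, then $\fh_y$ lies in $V\cap\Ad(\gamma)V$, which has
smaller dimension than $V$. By induction,
\begin{equation}\label{eq:moving}
\lambda(\cR\setminus\cR_0)\leq p^\star\Theta^{-\delta}.
\end{equation}

\medskip\noindent\textsc{Step 2: A subalgebra of small height.}
Let $\cA\subset\End(\fg)$ be the unital $\Q$-algebra generated by the
$\Ad(\gamma(y,h))$ with $(y,h)\in\cR_0$. Its elements preserve $V$. Consider the
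Lie subalgebra $\fl=\{x\in\fg:\ad(x)\in\cA\}$. We claim that
\begin{equation}\label{eq:claim}
\fh_y\not\subset\fl\qquad\text{for all }y\in E.
\end{equation}
The algebra $\cA$ is spanned by products of at most $d^2$ generators, hence by
integer matrices with entries at most $p^\star$. By Cramer's rule, $\fl$ and
$\fm=[\fl,\fl]$ have height at most $p^\star$. By Lemma~\ref{lem:algebra}, $\fm$
is semisimple.

Suppose $\fh_y\subset\fl$, so that $\fh_y=[\fh_y,\fh_y]\subset\fm$. If
$\fm\neq\fg$, Lemma~\ref{lem:conjugates} gives $\Theta\ll p^\star$, which is
false for small $\alpha$. If $\fm=\fg$, then $V$ is a proper ideal. It contains
$\fh_y$ and hence the conjugate $\fh$, which was excluded in
\S\ref{sec:standing}. This proves \eqref{eq:claim}.

\medskip\noindent\textsc{Step 3: A vector carried along by the returns.}
Let $\bG$ act on $\End(\fg)$ by left multiplication through $\Ad$. Let
$w\in W=\bigwedge^{\dim\cA}\End(\fg)$ span the line determined by $\cA$. For
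$(y,h)\in\cR_0$ we have $\gamma.w=\chi w$, where $\chi\in\Q^\times$ is a product
of $\dim\cA$ eigenvalues of $\Ad(\gamma)$. By Step 1, $\chi$ is a unit of
$\Z[1/p]$ and $2^{-d^2}\leq|\chi|\leq2^{d^2}$. Since $p$ is large, $\chi=\pm1$.

Let $u\in G_p$ act on $W\otimes\Q_p$ as $g_pug_p^{-1}$ does, and put
$w_y=u_{y,p}^{-1}.w$ for $y\in E$. The relation $\gamma.w=\pm w$ becomes
\begin{equation}\label{eq:carried}
w_{yh}=\pm h^{-1}.w_y\qquad\text{for }(y,h)\in\cR_0 .
\end{equation}

We check that, for almost every $y\in E$, the vector $w_y$ is not fixed by
$\theta_p(\SL_2(\Q_p))$. First, $\fh_p.w_y\neq0$ for all $y\in E$. Otherwise
$\fh_y.w=0$ by \eqref{eq:hy}, so $\ad(\fh_y)\cA\subset\cA$; as $1\in\cA$, this
contradicts \eqref{eq:claim}. Next, for $k\in H_p[0]$ we have $yk\in E$ and
$w_{yk}=k^{-1}.w_y$. Let $\fs$ be the span of the triple defining $\theta_p$.
Then $w_{yk}$ is fixed exactly when $\Ad(k)\fs$ annihilates $w_y$. The conjugates
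of $\fs$ span an ideal of $\fh_p$, hence all of $\fh_p$. So this condition
confines $k$ to a proper subvariety of a connected group, which is a Haar null
set. Since $\mu$ is $H_p[0]$-invariant, Fubini's theorem gives the assertion.

\medskip\noindent\textsc{Step 4: Reversing the returns.}
The involution $(y,h)\mapsto(yh,h^{-1})$ preserves $\lambda$. It replaces
$\gamma$ by $\gamma^{-1}$, so it also preserves $\cR_0$. Let $\|\cdot\|'$ be the
seminorm of Lemma~\ref{lem:expansion} on $W\otimes\Q_p$. The involution exchanges
$\|w_y\|'$ and $\|w_{yh}\|'$, so $\|w_{yh}\|'\leq\|w_y\|'$ on at least half of
$\cR_0$. By \eqref{eq:carried} and Lemma~\ref{lem:expansion},
\[
\lambda(\cR_0)\leq
2\lambda\bigl\{(y,h):\ y\in E,\ \|h^{-1}.w_y\|'\leq\|w_y\|'\bigr\}\ll p^{-1}.
\]
Together with \eqref{eq:returns} and \eqref{eq:moving} this gives
\[
\mu(E)^2\ll p^{-\kappa}+p^\star\Theta^{-\delta}\ll\Theta^{-\alpha\kappa}
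\]
for small $\alpha$. Hence $\mu(E)\leq\Theta^{-\alpha\kappa/3}$. The induction has
fewer than $N^2$ steps, so the final exponent depends only on $N$. \qed

\section{Attaining almost invariance at a second prime}\label{sec:invariance}

Let $Q=\Theta^{\delta_2}\geq R$, with $\delta_2$ to be chosen below.

\subsection{Generic points}

\begin{lemma}\label{lem:generic}
There are a good prime $p$ with $Q<p\leq Q^\star$ and a set
$Y_{\mathrm{gen}}\subset Y$ with $\mu(Y_{\mathrm{gen}})\geq\frac12$ such that
\[
|T_pf(y)-\mu(f)|\ll Q^{-1}\|f\|_{C^1}
\]
for all $y\in Y_{\mathrm{gen}}$ and all $f$ of level at most $Q$.
\end{lemma}

\begin{proof}
For each $L\leq Q$, Lemma~\ref{lem:volume} gives a partition $\mathcal P_L$ of
$X$ into at most $Q^\star$ Borel sets, each contained in some
$x\Omega(Q^{-1},L)$. Put
\[
\Phi(y)=\sum_{L\leq Q}\ \sum_{Z\in\mathcal P_L}|T_p1_Z(y)-\mu(Z)|.
\]
By \eqref{eq:gapY}, $\int\Phi\,d\mu\leq Q^\star p^{-\kappa}$. By
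\eqref{eq:primes} we can choose a good prime $Q<p\leq Q^\star$ that makes this at
most $1/(2Q)$. Let $Y_{\mathrm{gen}}=\{\Phi\leq Q^{-1}\}$. A function $f$ of
level $L$ is uniformly within $O(Q^{-1}\|f\|_{C^1})$ of a function that is
constant on the atoms of $\mathcal P_L$ and bounded by $\sup|f|$. The lemma
follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:invariance}}
Cover $X$ by at most $p^\star$ sets $x\Omega(\eps_0/3,p^{2N})$. One of them meets
$Y_{\mathrm{gen}}$ in a set $S$ with
\[
\mu(S)\geq p^{-\star}\geq Q^{-\star}>\Theta^{-\delta_1},
\]
where we choose $\delta_2$ small enough for the last inequality. Move the base
point to a point $y_0=[g]$ of $S$. Then $u_y\in\Omega(\eps_0,p^{2N})$ for every
$y\in S$.

\medskip\noindent\textsc{Step 1: Almost invariance under $u_y$.}
Let $y\in S$ and $u=u_y$. Write $u=u_pu'$, where $u'$ is trivial at $p$. Let $f$
have level at most $Q$. Since $p>Q$, the function $f$ is $G_p[0]$-invariant. For
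$h\in\operatorname{supp}\nu_p$, the element $u'$ commutes with $h$, and
$h^{-1}u_ph\in G_p[0]$ by \eqref{eq:support}. Therefore
\[
f(yh)=f\bigl(y_0hu'\cdot h^{-1}u_ph\bigr)=f(y_0hu')=f(y_0hu).
\]
Integrating over $h$ gives the exact identity
\[
T_pf(y)=T_p(u.f)(y_0).
\]
Translation by an element of $\Omega$ preserves levels and changes $C^1$-norms by
a bounded factor. Since $y$ and $y_0$ both lie in $Y_{\mathrm{gen}}$, we obtain
$\err_Q(u)\ll Q^{-1}$.

Now let $q$ be any prime and $k\in H_q[0]$. Apply this bound to $ku^{-1}.f$ and
to $u^{-1}.f$. These two functions have the same $\mu$-integral, so
\begin{equation}\label{eq:conjugate}
\err_Q\bigl(u_{y,q}\,k\,u_{y,q}^{-1}\bigr)=\err_Q(uku^{-1})\ll Q^{-1}
\qquad(y\in S,\ k\in H_q[0]).
\end{equation}

\medskip\noindent\textsc{Step 2: The choice of $q$.}
Since $\mu(S)>\Theta^{-\delta_1}$, Proposition~\ref{prop:closing} shows that the
algebras $\fh_y$, $y\in S$, span $\fg$. By \eqref{eq:basis} and
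Lemma~\ref{lem:conjugates}, there are linearly independent vectors
\[
x_i\in\fh_{y_i}\cap\Lambda,\qquad y_i\in S,\qquad |x_i|\ll\cpl(Y)
\qquad(1\leq i\leq d).
\]
They generate a sublattice of $\Lambda$ of index $J\ll\cpl(Y)^d$. By
\eqref{eq:primes} and the definition of $R$, some good prime $q\in[R,2R]$ does
not divide $J$. The vectors $x_i'=\Ad(g_q^{-1})x_i$ then form a $\Z_q$-basis of
$\fg_q[0]$.

\medskip\noindent\textsc{Step 3: Filling out $G_q[1]$.}
By \eqref{eq:hy} we have $x_i'\in\Ad(u_{y_i,q})\fh_q[0]$. So \eqref{eq:exp} and
\eqref{eq:conjugate} give $\err_Q(\exp(qtx_i'))\ll Q^{-1}$ for all $t\in\Z_q$. By
the Baker--Campbell--Hausdorff formula, the map
\[
\Z_q^d\to\fg_q[0],\qquad
(t_i)\mapsto q^{-1}\log\bigl(\exp(qt_1x_1')\cdots\exp(qt_dx_d')\bigr),
\]
is a convergent integral power series congruent to $\sum t_ix_i'$ modulo $q$. By
Hensel's lemma it is onto. Hence every element of $G_q[1]$ is a product of $d$
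elements $\exp(qt_ix_i')$. Finally, $\err_Q$ is subadditive on $G_q[0]$, because
this group preserves levels and $C^1$-norms. \qed

\section{Proof of the main theorems}\label{sec:proof}

\subsection{The case $F=\Q$}
We no longer assume \eqref{eq:standing}. We first prove the theorem with a
logarithmic loss.

\begin{proposition}\label{prop:weak}
There is $\delta=\delta(N)\in(0,1)$ such that, for $f$ of level $L$,
\[
|\mu_Y(f)-\mu_X(f)|\ll
\cpl(X)\,\log(2+\cpl(Y))\,\mcpl(Y)^{-\delta}\,L\,\|f\|_{C^1}.
\]
\end{proposition}

\begin{proof}
We may assume that $\bH\neq\bG$, $\mu_X(f)=0$ and $\|f\|_{C^1}\leq1$. We may also
assume $RL\leq\Theta^\delta$, since otherwise the bound is trivial. For
$\delta\leq\min\{1/A_0,\delta_2\}$, condition \eqref{eq:standing} then holds, and
Proposition~\ref{prop:invariance} provides $q\leq2R$ and $Q\geq L$. Let $n\geq0$
be maximal with $Lq^{2Nn}\leq Q$, and put
\[
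f_1=T_q^nf,\qquad f_2=\int_{G_q[1]}k.f_1\,dk ,
\]
where $dk$ is the Haar probability measure. Both functions have $C^1$-norm at
most $1$. By \eqref{eq:support}, $f_1$ has level $Lq^{2Nn}\leq Q$. Since $\mu$ is
$H_q$-invariant, Proposition~\ref{prop:invariance} gives
\[
\mu(f)=\mu(f_1)=\mu(f_2)+O(Q^{-1}).
\]
By \eqref{eq:gapX} and the maximality of $n$,
\[
\|f_2\|_{L^2(\mu_X)}\leq q^{-\kappa n}\leq(RL)^\star Q^{-\kappa/(2N)}.
\]
On the other hand, $f_2$ has level $Lq$. If $|f_2(x)|=s>0$, then $|f_2|\geq s/2$
on $x\Omega(\eps,Lq)$ for some $\eps\gg s$. Lemma~\ref{lem:volume} then gives
$\|f_2\|_{L^2(\mu_X)}\gg(RL/s)^{-\star}$. Comparing the two bounds, we find
$A=A(N)$ with
\[
|\mu(f)|\ll\sup|f_2|+Q^{-1}\ll(RL)^A\Theta^{-1/A}\leq\Theta^{A\delta-1/A}.
\]
This is at most $\Theta^{-\delta}$ once $\delta\leq1/(A^2+A)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $F=\Q$]
We remove the logarithm by passing through a chain of intermediate periods. All
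groups in this proof are connected semisimple $\Q$-groups between $\bH$ and
$\bG$. Put
\[
c(\bM)=2+\cpl(Y_\bM)\asymp\cpl(Y_\bM),\qquad
m(\bM)=\min_{\bM'\subsetneq\bM}c(\bM'),\qquad b=4/\delta,
\]
with $m(\bH)=\infty$. Note that $m(\bM)\geq m(\bG)$.

Start from $\bG_0=\bG$. If $\bG_i\neq\bH$, let $\bG_{i+1}$ have least dimension
among the groups $\bM\subsetneq\bG_i$ with
\[
c(\bM)\leq m(\bG_i)^{b^{\,d-\dim\bM}} .
\]
Such groups exist, since one attaining $m(\bG_i)$ qualifies. No proper subgroup
of $\bG_{i+1}$ qualifies. Hence
\[
\log c(\bG_{i+1})\ll\log m(\bG_i),\qquad m(\bG_{i+1})\geq c(\bG_{i+1})^b.
\]
The chain reaches $\bH$ in at most $d$ steps.

The restriction of $f$ to $Y_{\bG_i}$ has level $L$ and $C^1$-norm
$\ll\|f\|_{C^1}$. Proposition~\ref{prop:weak} for the pair
$\bG_{i+1}\subset\bG_i$ gives
\[
|\mu_{Y_{\bG_{i+1}}}(f)-\mu_{Y_{\bG_i}}(f)|
\ll c(\bG_i)\,m(\bG_i)^{-\delta/2}L\,\|f\|_{C^1}.
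\]
For $i\geq1$ we have $c(\bG_i)\leq m(\bG_i)^{\delta/4}$. Summing over $i$, we
obtain
\begin{equation}\label{eq:overQ}
|\mu_Y(f)-\mu_X(f)|\ll\cpl(X)\,\mcpl(Y)^{-\delta/4}L\,\|f\|_{C^1},
\end{equation}
which proves the theorem over $\Q$.
\end{proof}

\subsection{The number field case}\label{sec:numberfield}
Constants and exponents may now also depend on $r=[F:\Q]$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Minkowski's second theorem, $\cO_F$ has a $\Z$-basis
$\alpha_1,\dots,\alpha_r$ all of whose conjugates are $\ll D_F^{1/2}$. This basis
embeds $\Mat_N(F)$ in $\Mat_{Nr}(\Q)$. The embedding respects integrality and
congruences modulo $L$ in both directions, and it distorts archimedean norms by a
factor $\ll D_F^\star$. It identifies $Y\subset X$, with their measures, with
periods $Y'\subset X'$ of the anisotropic $\Q$-groups
$\operatorname{Res}_{F/\Q}\bH\subset\operatorname{Res}_{F/\Q}\bG$. Levels are
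unchanged, and $C^1$-norms change by a factor $\ll D_F^\star$.

The lattice $\Lambda\subset\fg$ attached to $X'$ is an $\cO_F$-module. For an
$F$-subspace $V\subset\fg$, write $V\cap\Lambda=\bigoplus_{i=1}^k\mathfrak a_ix_i$
with fractional ideals $\mathfrak a_i$, and let $\xi=x_1\wedge\dots\wedge x_k$
over $F$. Then
$\prod_{v\nmid\infty}\|g_v^{-1}.\xi\|_v=\prod_i\operatorname{Nr}(\mathfrak a_i)$,
and $\mathfrak a_i$ has covolume
$\asymp D_F^{1/2}\operatorname{Nr}(\mathfrak a_i)$ in $F\otimes\R$. So
$\height(V)$ and $\prod_v\|g_v^{-1}.\xi\|_v$ agree up to a factor
$\ll D_F^\star$. In particular $\cpl(X')\ll D_F^\star\cpl(X)$.

We may assume $\bH\neq\bG$. Let $\fh\subset\fm\subsetneq\fg$ be a semisimple
$\Q$-subalgebra attaining $\mcpl(Y')$, and put
\[
\fm_0=\{x\in\fg:\ \alpha_ix\in\fm\text{ for all }i\}.
\]
This is the largest $F$-subspace of $\fm$, so it contains $\fh$. It is an ideal
of $\fm$ because the bracket is $F$-bilinear. Hence $\fm_0$ is a proper
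semisimple $F$-subalgebra of $\fg$. Multiplication by $\alpha_i$ acts on
$\Lambda$ by an integer matrix with entries $\ll(D_F\cpl(X))^\star$. Cramer's
rule now gives
\[
\mcpl(Y)\ll D_F^\star\height(\fm_0)\ll\bigl(D_F\,\cpl(X)\,\mcpl(Y')\bigr)^\star .
\]
The theorem follows from \eqref{eq:overQ} applied to $Y'\subset X'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intermediate}]
Put $b=A_1(A_1+2)$. Choose a connected semisimple $F$-group
$\bH\subset\bM\subset\bG$ of least dimension with
$\cpl(Y_\bM)\leq t_\bM:=B^{b^{-\dim\bM}}$. If $A_2$ is large, $\bG$ itself
qualifies. Every smaller intermediate group has complexity greater than
$t_\bM^b$. Theorem~\ref{thm:main} with ambient space $Y_\bM$ gives
\[
|\mu_Y(f)-\mu_{Y_\bM}(f)|\ll D_F^{A_1}t_\bM^{-2}L\,\|f\|_{C^1}.
\]
Since $B^{b^{-N^2}}\leq t_\bM\leq B$, the theorem follows for large $A_2$.
\end{proof}

\appendix

\section{Volume and complexity of the ambient space}\label{app:volume}

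\begin{proof}[Proof of Lemma~\ref{lem:volume}]
Write $x=[g']$ with $g'\in gG$, and suppose $xu=xu'$ with $u,u'\in\Omega$. Then
$\gamma=g'u'u^{-1}g'^{-1}$ lies in $\bG(\Q)$. Its characteristic polynomial is
integral at every prime, so it equals $(t-1)^N$ by the choice of $\eps_0$. Thus
$\gamma$ is unipotent, and therefore trivial. This proves injectivity.

Let $j\colon\widetilde\bG(\A)\to G$ be the covering map followed by
$x\mapsto g^{-1}xg$, and let $z\ll1$ be the degree of the covering. Take the
invariant top form on $\widetilde\bG$ whose value on a basis of $\Lambda$ is $1$,
and let $\omega=\prod_v\omega_v$ be the associated Tamagawa measure. Since
$\widetilde\bG$ is simply connected, $\widetilde\bG(\Q)\backslash\widetilde\bG(\A)$
has $\omega$-measure one; see \cite{Kottwitz} and \cite[\S5.3]{PR}. By
injectivity, a left translate of $j^{-1}\Omega$ maps at most $z$-to-one to this
quotient. Hence
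\[
\mu_X(x\Omega(\eps,L))\geq z^{-1}\omega\bigl(j^{-1}\Omega(\eps,L)\bigr),
\]
and it remains to bound the local factors on the right.

The real factor is $\gg\eps^d/\height(\fg)$. At any prime $\ell$, the set
$\exp(zL\ell^2\fg_\ell[0])$ consists of $z$-th powers, so it lies in $K(L)$. The
exponential has unit Jacobian there. The factor at $\ell$ is therefore at least
$|zL\ell^2|_\ell^d$. We use this bound when $\ell$ divides $L$ or is not good for
$\fg$. These primes together contribute
$\gg(L\Delta(\fg))^{-3d}\gg(cL)^{-\star}$.

At each remaining prime, let $\mathcal G$ be the model from Lemma~\ref{lem:good}.
The factor is at least
\[
\omega_\ell(\mathcal G(\Z_\ell))=\ell^{-d}\,\#\mathcal G(\mathbb F_\ell)
=\prod_i(1-\zeta_i\ell^{-d_i})\geq(1-\ell^{-2})^N .
\]
Here we used Steinberg's order formula \cite[\S11]{Steinberg}, in which the
$\zeta_i$ are roots of unity, $d_i\geq2$, and the number of factors is the
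absolute rank. The product over these primes is $\gg1$, which proves the volume
bound.

Finally, choose a maximal family of disjoint sets $x_i\Omega(\eps/3,L)$. It has
$\ll(cL/\eps)^\star$ members, and the sets $x_i\Omega(\eps,L)$ cover $X$.
\end{proof}

\end{document}
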